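\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\gr}{\mathrm{Gr}}
\newcommand{\wt}{\widetilde}
\newcommand{\sm}{\smallsetminus}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\begin{document}

\title{Local monodromy and the domain of definition of period maps}
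\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a polarized integral variation of Hodge structures on the complement of an arbitrary divisor in a smooth variety. We give two necessary and sufficient conditions for its period map to extend, at a given point, to the Baily--Borel compactification of the image. If the monodromy is unipotent in codimension one, the condition is that the local monodromy group be unipotent. If the degenerations in codimension one are cohomologically insignificant, for instance nodal, the condition is that the point be insignificant as well. As an application, we determine the indeterminacy locus of the period map for every very ample linear system $|L|$ on every smooth projective variety $Y$, in terms of the Hodge numbers of the singular members. When $K_Y+L$ is globally generated, this is the locus where the minimal exponent is less than $\lfloor \frac{1}{2}\dim Y\rfloor$.
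\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic question about a period map is how far it extends over the boundary. Let $B$ be a smooth quasi-projective variety, let $\Delta\subset B$ be a divisor, and let $\V$ be a polarized variation of $\Z$-Hodge structures of weight $w$ on $U:=B\sm\Delta$. The closure of the period image is quasi-projective \cite{BBT23}, and Bakker, Filipazzi, Mauri, and Tsimerman \cite{BFMT25} have constructed its Baily--Borel compactification. We thus have a rational map
$$
\overline\Phi:B\dashrightarrow \overline M^{\rm BB}.
$$
It is regular wherever $\Delta$ has normal crossings, by Borel \cite{Borel72} in the classical case and by \cite{BFMT25} in general. Discriminants of natural families, however, rarely have normal crossings, and the problem is to decide which of their singular points are points of indeterminacy.

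The known answers concern particular families. For quartic surfaces, the indeterminacy locus was predicted by Laza and O'Grady \cite{LOG18} and established by Ascher, DeVleming, and Liu \cite{ADL23}. Park \cite{Park26} recently determined it for hypersurfaces in projective space. His proof computes the degree of the Griffiths bundle on pencils with isolated singularities, and then reduces to that case by deforming equations. He also showed that the period map of a family of $w$-dimensional varieties extends at the fibers with $\lfloor\frac{w-1}{2}\rfloor$-Du Bois hypersurface singularities.

In this paper, we solve the problem for abstract variations of Hodge structures, under either of two assumptions at the generic points of $\Delta$. Nothing is assumed about the singularities of $\Delta$. For $b\in B$, the \emph{local monodromy group} $\Gamma_b$ is the monodromy group of $\V$ on $N\cap U$, where $N$ is a small ball around $b$. Our first result applies to every family that is semistable in codimension one.

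\begin{thm}\label{thm:unipotent}
Suppose that the monodromy of $\V$ around each component of $\Delta$ is unipotent. Then $\overline\Phi$ is regular at $b\in B$ if and only if $\Gamma_b$ is a unipotent group.
\end{thm}

This does not cover nodal degenerations of even dimension, whose monodromy is a reflection. In that case the answer is Hodge-theoretic. The space $V_b$ of rational classes invariant under $\Gamma_b$ carries a mixed Hodge structure, and
$$
\dim \gr_F^pV_{b,\C}\le h^{p,w-p}\quad\text{for all }p,
$$
where $h^{p,q}$ are the Hodge numbers of $\V$. We say that $b$ is \emph{$m$-insignificant} if equality holds for all $p\le m$, and \emph{insignificant} if it holds for all $p<w/2$. The terminology goes back to the cohomologically insignificant degenerations of Dolgachev \cite{Dolgachev81} and Steenbrink \cite{Steenbrink81}, which concern $p=0$. For larger $p$, conditions of this kind were studied by Friedman and Laza \cite{FL24}.

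\begin{thm}\label{thm:insignificant}
The map $\overline\Phi$ is regular at every insignificant point. If all points outside a closed subset of codimension at least two are insignificant, then the domain of definition of $\overline\Phi$ is exactly the set of insignificant points.
\end{thm}

For a family with smooth total space, the condition can be tested on a single one-parameter smoothing.

\begin{cor}\label{cor:families}
Let $f:\X\to B$ be a surjective projective morphism of smooth quasi-projective varieties, and let $\V$ be the variation given by $H^w$ of the smooth fibers. Suppose that one of the following holds outside a closed subset of $B$ of codimension at least two:
\begin{enumerate}
\item the fibers have at worst ordinary double points;
\item $w\le 2$ and the fibers have Du Bois singularities.
\end{enumerate}
Fix a smooth pointed curve $(T,0)\to (B,b)$ over whose general point $f$ is smooth. Then $\overline\Phi$ is regular at $b$ if and only if the specialization map
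$$
\gr_F^pH^w(\X_b,\C)\to \gr_F^pH^w_{\lim}(\X_T/T,\C)
$$
is surjective for all $p<w/2$.
\end{cor}

The fiber $\X_b$ may be non-reduced or have excess dimension. For linear systems, the criterion becomes numerical and holds without exceptions.

\begin{thm}\label{thm:linear systems}
Let $Y$ be a smooth projective variety of dimension $n\ge 2$, and let $L$ be a very ample line bundle on $Y$. Let $\overline\Phi:|L|\dashrightarrow\overline M^{\rm BB}$ be the period map for $H^{n-1}$ of the smooth members $X_t$, and let $X\in|L|$ be any member.
\begin{enumerate}
\item The map $\overline\Phi$ is regular at $[X]$ if and only if
$$
\dim\gr_F^pH^{n-1}(X,\C)=h^{p,n-1-p}(X_t)\quad\text{for all }p\le \lfloor\tfrac n2\rfloor-1.
$$
\item Suppose that $\omega_Y\otimes L$ is globally generated, or that $X$ has isolated singularities. Then $\overline\Phi$ is regular at $[X]$ if and only if the minimal exponent satisfies $\wt\alpha(X)\ge\lfloor\frac n2\rfloor$.
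\end{enumerate}
\end{thm}

By \cite[Lemma 3.2]{Park26}, the inequality in (2) describes nodes when $n$ is even, and suspensions of semi-log canonical surface singularities when $n$ is odd. For $Y=\P^n$, statement (2) is due to Park \cite{Park26}. He also treats non-isolated singularities in degree at most $n$, for which we obtain only the criterion (1). Some positivity is needed in (2), since the period map of cubic surfaces is constant.

A moduli space of Calabi--Yau varieties has a second compactification $\overline M^{\rm BBH}$, polarized by the Hodge bundle \cite{BFMT25}. The following extends the first assertion of \cite[Theorem 1.2]{Park26} from $\P^n$ to Fano manifolds.

\begin{cor}\label{cor:CY}
Let $Y$ be a Fano manifold of dimension at least two with $-K_Y$ very ample. Then the moduli map $|-K_Y|\dashrightarrow\overline M^{\rm BBH}$ is regular exactly at the semi-log canonical members.
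\end{cor}

The main step toward Theorem \ref{thm:insignificant} is a purity theorem, which holds at every level of the Hodge filtration. Let $g:S\to B$ be a Galois alteration on which the boundary has normal crossings and the monodromy is unipotent; see Section \ref{sec:models}. Let $\cV_S$ be the canonical extension of $g^*\V$, and set
$$
\lambda_p:=\det(\cV_S/F^{p+1}\cV_S)^{-1}.
$$
We say that $\lambda_p$ is \emph{trivial over $b$} if it has degree zero on every curve in $g^{-1}(b)$.

\begin{thm}\label{thm:purity}
Let $m\ge 0$. Suppose that, in a neighborhood of $b$, all points outside a closed subset of codimension at least two are $m$-insignificant. Then $b$ is $m$-insignificant if and only if $\lambda_0,\dots,\lambda_m$ are trivial over $b$.
\end{thm}

To prove it, we cut $B$ down to a surface, where the quotients $\cV/F^{p+1}$ extend across $b$ as vector bundles. The negativity of the kernel of the Higgs field, due to Zuo \cite{Zuo00} and Brunebarbe \cite{Brunebarbe18}, shows that their sections acquire no poles on $S$. The hypothesis on degrees then forces them to agree with the canonical extensions, and Hodge theory on the exceptional curves produces the required invariant classes. As in \cite[Sections 3 and 4]{Park26}, regularity is detected by the Griffiths bundle, and the negativity of exceptional divisors is essential.

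We do not obtain a criterion for variations that are neither unipotent nor insignificant in codimension one. Theorems \ref{thm:unipotent} and \ref{thm:insignificant} fail for these as stated, because $\overline\Phi$ is always regular when $B$ is a curve. They also fail for singular $B$, as one sees by twisting a constant variation on $(\C^2\sm 0)/\pm1$ by the sign character.

We work over $\C$. Variations are assumed effective, so that $\gr_F^p=0$ for $p<0$, and integral cohomology is taken modulo torsion.

\section{Preliminaries}

\subsection{Unipotent models and Hodge bundles}\label{sec:models}

Regularity, insignificance, and $\Gamma_b$ are local at $b$, and they are unchanged when $\Delta$ is enlarged. We may therefore compactify and assume that $B$ is projective, imposing the hypotheses in codimension one only near $b$.

\begin{defn}
A \emph{model} is a morphism $g:S\to B$ from a smooth projective variety, possibly disconnected, such that $D:=g^{-1}(\Delta)$ is a simple normal crossing divisor and $g^*\V$ has unipotent monodromy along $D$. It is \emph{Galois} if a finite group $G$ acts on $S$ over $B$ and makes $S\sm D\to U$ a $G$-torsor.
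\end{defn}

To construct a Galois model, normalize $B$ in the Galois cover of $U$ trivializing $\V/3\V$ and take an equivariant log resolution. The local monodromies are quasi-unipotent and congruent to $1$ modulo $3$, hence unipotent. For a Galois model, we have $(g_*\O_S)^G=\O_B$ since $B$ is normal.

On any model, the canonical extension $\cV_S$ is filtered by subbundles $F^p$ \cite{Schmid73}, and its formation commutes with morphisms of models. Put
$$
\cQ_{p,S}:=\cV_S/F^{p+1},\qquad \cE^p:=F^p/F^{p+1},\qquad \cE:=\bigoplus_p\cE^p.
$$
By Griffiths transversality, the connection induces an operator
\begin{equation}\label{eqn:truncated}
\nabla:\cQ_{p,S}\to\cQ_{p-1,S}\otimes\Omega^1_S(\log D),\qquad \nabla(as)=a\nabla s+\bar s\otimes da,
\end{equation}
where $\bar s$ is the image of $s$ in $\cQ_{p-1,S}$. Its restriction to $\cE^p\subset\cQ_{p,S}$ is the Higgs field $\theta$. The line bundle $\det\cV_S$ is torsion, and the polarization identifies the dual of $\cQ_{p,S}$ with $F^{w-p}$. Hence
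\begin{equation}\label{eqn:duality}
\lambda_p\simeq\det F^{w-p},\qquad \lambda_p\simeq_\Q\det F^{p+1}\simeq\lambda_{w-1-p}.
\end{equation}

We need to restrict these bundles to curves in the boundary. Let $\nu:C\to S$ be a morphism from a smooth projective curve. Let $D_i$, $i\in I$, be the components of $D$ containing $\nu(C)$, and let $C^\circ$ be the complement in $C$ of the remaining components. The sum of the residues along the $D_i$ defines a monodromy weight filtration $W$ on $\nu^*\cV_S$. By \cite{Schmid73,CK82}, each $\gr_k^W\nu^*\cV_S$, with the induced filtration, is the canonical extension of a polarizable variation of Hodge structures on $C^\circ$ with unipotent local monodromy; see also \cite{Brunebarbe18}. We call these the \emph{graded variations} on $C$. The map $\nu^*\theta$ preserves $W$ and induces their Higgs fields.

The next lemma is known \cite{Zuo00,Brunebarbe18}; we recall the argument.

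\begin{lem}\label{lem:negativity}
In this setting, the following hold.
\begin{enumerate}
\item If $\mathcal A\subset\nu^*\cE$ is a subsheaf with $\theta(\mathcal A)\subset\mathcal A\otimes\nu^*\Omega^1_S(\log D)$, then $\deg\mathcal A\le0$.
\item We have $\deg\nu^*\lambda_p\ge0$ for all $p$. These degrees all vanish if and only if the graded variations on $C$ have flat Hodge filtrations.
\end{enumerate}
\end{lem}

\begin{proof}
The logarithmic Higgs bundle of a polarizable variation on a curve, with unipotent local monodromy, is semistable of degree zero \cite{Simpson90}. Each $\gr^W_k\mathcal A$ is a Higgs subsheaf of such a bundle, which gives (1). Taking $\mathcal A=\bigoplus_{q\le p}\nu^*\cE^q$ gives the inequality in (2). Finally, $\sum_p\deg\nu^*\lambda_p$ is the sum of the degrees of the Griffiths bundles of the graded variations. By the curvature formula \cite[Section 7]{Griffiths70} and the norm estimates of \cite{Schmid73}, each of these degrees is a positive multiple of the integral of the squared norm of the Higgs field.
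\end{proof}

\subsection{Baily--Borel compactifications}

The \emph{Griffiths bundle} of a model is $\bigotimes_{p=1}^w\det F^p$. By \eqref{eqn:duality}, it is isomorphic to $\lambda_0\otimes\dots\otimes\lambda_{w-1}$.

\begin{thm}[{\cite[Theorems 1.1 and 1.2, Corollaries 1.8 and 7.9]{BFMT25}}]\label{thm:BFMT}
Let $S$ be a Galois model. The period map extends to a morphism $S\to\overline M^{\rm BB}$, and the Griffiths bundle is the pullback of an ample $\Q$-line bundle. If $\V$ is the middle cohomology of a family of polarized Calabi--Yau manifolds, then the moduli map extends to a morphism $S\to\overline M^{\rm BBH}$, and $F^w\cV_S$ is the pullback of an ample $\Q$-line bundle.
\end{thm}

\begin{lem}\label{lem:regularity}
The map $\overline\Phi$ is regular at $b$ if and only if $\lambda_p$ is trivial over $b$ for all $p<w/2$, or equivalently for all $p$. In the Calabi--Yau case, $B\dashrightarrow\overline M^{\rm BBH}$ is regular at $b$ if and only if $\lambda_0$ is trivial over $b$.
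\end{lem}

\begin{proof}
The graph of $\overline\Phi$ is the image of $S$ in $B\times\overline M^{\rm BB}$. By Zariski's main theorem, $\overline\Phi$ is regular at $b$ if and only if $g^{-1}(b)$ has finite image in $\overline M^{\rm BB}$. By Theorem \ref{thm:BFMT}, this means that the Griffiths bundle has degree zero on every curve in $g^{-1}(b)$. Now apply Lemma \ref{lem:negativity}(2) and \eqref{eqn:duality}. The second statement is proved in the same way.
\end{proof}

\subsection{Local invariant classes}

Let $j:U\to B$ be the inclusion, so that $V_b=(j_*\V_\Q)_b$. Saito's theory \cite{Saito90} equips this stalk with a mixed Hodge structure, compatibly with the base change maps.

Let $g:S\to B$ be a model and $x\in g^{-1}(b)$. The stalk $V_x$ attached to $g^*\V$ is the common kernel of the residues at $x$, and it is a sub-mixed Hodge structure of the limit mixed Hodge structure on the fiber $\cV_S(x)$. An element of $V_{b,\C}$ is a single-valued flat section near $b$. Its pullback extends to a section of $\cV_S$ near $g^{-1}(b)$, and evaluation at $x$ is the composite
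\begin{equation}\label{eqn:evaluation}
V_{b,\C}\hookrightarrow V_{x,\C}\hookrightarrow\cV_S(x)
\end{equation}
of injective morphisms of mixed Hodge structures. Such morphisms are strict for $F$. This proves the inequality stated in the introduction, as well as the following.

\begin{lem}\label{lem:evaluation}
For any model and any $x\in g^{-1}(b)$, the point $b$ is $m$-insignificant if and only if the evaluation map $V_{b,\C}\to\cQ_{m,S}(x)$ is surjective. In this case, $V_{b,\C}/F^{p+1}\to\cQ_{p,S}(x)$ is an isomorphism for all $p\le m$.
\end{lem}

\subsection{Minimal exponents and the Hodge filtration}

Let $X$ be an effective divisor on a smooth projective variety $Y$ of dimension $n$. The minimal exponent $\wt\alpha_x(X)$ is minus the largest root of $b(s)/(s+1)$, where $b(s)$ is the Bernstein--Sato polynomial of a local equation at $x$. We write $\wt\alpha(X)$ for its minimum over $X$. It is $+\infty$ at a smooth point and $\frac n2$ at a node. We have $\wt\alpha(X)\ge1$ if and only if $(Y,X)$ is log canonical, that is, $X$ is semi-log canonical \cite[Theorem 4.9]{Kollar13}.

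The $\mathcal D$-module $\mathcal M:=\O_Y(*X)/\O_Y$ has a Hodge filtration $F_k$ and a pole order filtration $P_k:=\O_Y((k+1)X)/\O_Y$, for $k\ge0$. For $0\le p\le n$, consider the complex
$$
P_p^\bullet(X):=\left[\Omega_Y^{n-p}\otimes P_0\to\Omega_Y^{n-p+1}\otimes P_1\to\dots\to\Omega_Y^n\otimes P_p\right]
$$
in degrees $n-p,\dots,n$. Define $F_p^\bullet(X)$ in the same way.

\begin{thm}[\cite{Saito90,Saito16,MP20}]\label{thm:Hodge ideals}
With this notation:
\begin{enumerate}
\item We have $F_k\subset P_k$, with equality near $x$ if and only if $\wt\alpha_x(X)\ge k+1$.
\item The natural map $\HH^i(F_p^\bullet(X))\to H^{i+1}_X(Y,\C)$ is injective, with image $F^{n-p}H_X^{i+1}(Y,\C)$.
\end{enumerate}
\end{thm}

Part (1) is usually stated for reduced $X$. At a non-reduced point, both conditions fail.

\section{Extendability of the period map}

We begin with the sufficiency of the two criteria, which needs no assumption in codimension one. Fix a Galois model $g:S\to B$.

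\begin{lem}\label{lem:frame}
Let $c\in B$ be $m$-insignificant, and let $p\le m$. Then there is an analytic neighborhood $N$ of $c$ such that $\cQ_{p,S}$ has a $G$-invariant frame on $g^{-1}(N)$ consisting of images of elements of $V_{c,\C}$. This frame is annihilated by $\nabla$. In particular, $\lambda_p$ is trivial over $c$.
\end{lem}

\begin{proof}
Lift a basis of $V_{c,\C}/F^{p+1}$ to $V_{c,\C}$. The pullbacks are $G$-invariant flat sections of $\cV_S$. By Lemma \ref{lem:evaluation}, their images form a basis of $\cQ_{p,S}(x)$ for every $x\in g^{-1}(c)$. Since $g$ is proper, they form a frame over a neighborhood of $c$.
\end{proof}

\begin{prop}\label{prop:sufficiency}
If $b$ is insignificant, or if $\Gamma_b$ is unipotent, then $\overline\Phi$ is regular at $b$.
\end{prop}

\begin{proof}
The first case follows from Lemmas \ref{lem:frame} and \ref{lem:regularity}.

Suppose that $\Gamma_b$ is unipotent, and let $C$ be the normalization of a curve in $g^{-1}(b)$. The monodromy of a graded variation along a loop in $C^\circ$ is induced by the monodromy of $g^*\V$ along a nearby loop in $S\sm D$. The latter loop maps into a small ball around $b$. Hence the graded variations have unipotent monodromy groups. By the semisimplicity theorem and the theorem of the fixed part \cite[Section 7]{Schmid73}, they are constant. We conclude by Lemmas \ref{lem:negativity}(2) and \ref{lem:regularity}.
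\end{proof}

\section{Reduction to surfaces}

For the converse statements, we pass to a two-dimensional slice. We use the local Lefschetz theorem of Hamm and L\^e \cite[Th\'eor\`eme 0.2.1]{HL73}: if $\Delta\subset(\C^r,0)$ is a hypersurface germ, $r\ge3$, and $H$ is a general hyperplane through $0$, then
$$
\pi_1((N\cap H)\sm\Delta)\to\pi_1(N\sm\Delta)
$$
is surjective for a small ball $N$.

\begin{lem}\label{lem:slice}
Suppose that $\dim B\ge2$ and $b\in\Delta$. Let $Z\subset B$ be closed of codimension at least two. Then there exist a smooth projective surface $B'\to B$, a point $b'$ over $b$, and a Galois model $g':S'\to B'$ of the pulled-back variation, with the following properties.
\begin{enumerate}
\item A punctured neighborhood of $b'$ maps into $B\sm Z$.
\item We have $\Gamma_{b'}=\Gamma_b$, and $V_b\to V_{b'}$ is an isomorphism of mixed Hodge structures.
\item A point of $B'$ over an $m$-insignificant point is $m$-insignificant.
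\item If $\lambda_p$ is trivial over $b$, then it is trivial over $b'$.
\item The fiber $g'^{-1}(b')$ is a union of boundary components of $S'$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose \'etale coordinates centered at $b$, take the preimage of a general plane through the origin, and compactify it. Then (1) holds, and $\Gamma_{b'}=\Gamma_b$ by the Lefschetz theorem. For any $c'\in B'$ over $c\in B$, the inclusion $V_c\subset V_{c'}$ is a morphism of mixed Hodge structures. This gives (2) and (3).

Let $S'$ be an equivariant log resolution of the closure of $(S\sm D)\times_BB'$ in $S\times_BB'$. After blowing up the isolated points of the fiber over $b'$, we have (5). Since $\lambda_p$ pulls back along $S'\to S$, we also have (4).
\end{proof}

\section{Descent of Hodge bundles}

In this section, $B$ is a surface, $g:S\to B$ is a Galois model, and $E:=g^{-1}(b)_{\rm red}$ is a union of components of $D$. Since $g$ is generically finite and contracts $E$, the intersection matrix of $E$ is negative definite. We assume that all points near $b$, other than $b$ itself, are $m$-insignificant.

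For $p\le m$, define
$$
\cQ_{p,B}:=\left((g_*\cQ_{p,S})^G\right)^{**}.
$$
This sheaf is reflexive on a smooth surface, so it is locally free. We work in a neighborhood of $b$. Near a point $c\ne b$, the frame of Lemma \ref{lem:frame} is a frame of $\cQ_{p,B}$. Therefore
\begin{equation}\label{eqn:identification}
g^*\cQ_{p,B}=\cQ_{p,S}\quad\text{away from }E,
\end{equation}
and we have holomorphic operators
\begin{equation}\label{eqn:operators on B}
\cQ_{p,B}\to\cQ_{p-1,B},\qquad\nabla:\cQ_{p,B}\to\cQ_{p-1,B}\otimes\Omega^1_B
\end{equation}
away from $b$. The second operator has no poles along $\Delta$ because it annihilates the frame. By Hartogs' theorem, both operators are defined at $b$ as well.

\begin{prop}\label{prop:descent}
If $\lambda_0,\dots,\lambda_m$ are trivial over $b$, then \eqref{eqn:identification} extends to an isomorphism across $E$ for all $p\le m$.
\end{prop}

\begin{proof}
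We argue by induction on $p$. Both sides vanish for $p=-1$.

\smallskip
\noindent\textit{Step 1.} For every local section $s$ of $\cQ_{p,B}$ at $b$, the rational section $\sigma:=g^*s$ of $\cQ_{p,S}$ has no poles along $E$.
\smallskip

By \eqref{eqn:operators on B} and the induction hypothesis, $\bar\sigma$ and $\nabla\sigma$ are regular near $E$. Let $Z$ be the polar divisor of $\sigma$ near $E$. It is supported on $E$. Suppose that $Z\ne0$. Since $Z^2<0$, some component $C$ of $Z$ satisfies $Z\cdot C<0$. The leading coefficient of $\sigma$ is a nonzero homomorphism
$$
\varphi:\O_S(-Z)|_C\to\cQ_{p,S}|_C.
$$
Its image lies in $\cE^p|_C$, because $\bar\sigma$ is regular.

We claim that $\theta\circ\varphi=0$. At a general point of $C$, let $t$ be an equation of $C$, and let $a\ge1$ be the multiplicity of $C$ in $Z$. By \eqref{eqn:truncated},
$$
\nabla(t^a\sigma)=t^a\left(\nabla\sigma+a\,\bar\sigma\otimes\frac{dt}{t}\right)
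$$
vanishes along $C$ as a section of $\cQ_{p-1,S}\otimes\Omega^1_S(\log D)$. Write $t^a\sigma=e+tu$, where $e$ and $u$ are local sections of $\cE^p$ and $\cQ_{p,S}$. The same formula shows that $\nabla(tu)$ vanishes along $C$. Hence $\theta(e)|_C=0$, as claimed.

Thus the image of $\varphi$ is a $\theta$-invariant subsheaf of $\cE|_C$ of degree $-Z\cdot C>0$. This contradicts Lemma \ref{lem:negativity}(1).

\smallskip
\noindent\textit{Step 2.} The resulting map $g^*\cQ_{p,B}\to\cQ_{p,S}$ is an isomorphism.
\smallskip

Its determinant vanishes on an effective divisor $Z'$ supported on $E$, and
$$
\O_S(Z')\simeq\lambda_p^{-1}\otimes g^*(\det\cQ_{p,B})^{-1}
$$
near $E$. The right side has degree zero on each component of $E$. Therefore $Z'^2=0$, and so $Z'=0$.
\end{proof}

We next pass from sections of $\cQ_{m,B}$ to invariant classes.

\begin{prop}\label{prop:lifting}
If $g^*\cQ_{p,B}=\cQ_{p,S}$ near $E$ for all $p\le m$, then $b$ is $m$-insignificant.
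\end{prop}

\begin{proof}
Let $s$ be a local section of $\cQ_{m,B}$ at $b$, and set $\sigma:=g^*s$. Such sections generate $\cQ_{m,S}$ along $E$. By Lemma \ref{lem:evaluation}, it suffices to find an element of $V_{b,\C}$ whose image in $\cQ_{m,S}|_E$ is $\sigma|_E$.

If a function $y$ vanishes at $b$, then $g^*dy$ vanishes along $E$ as a section of $\Omega^1_S(\log D)$. It follows from \eqref{eqn:operators on B} that
\begin{equation}\label{eqn:horizontal}
(\nabla\sigma)|_C=0\quad\text{in}\quad\left(\cQ_{m-1,S}\otimes\Omega^1_S(\log D)\right)|_C
\end{equation}
for every component $C$ of $E$. Let $\mathcal L$ be the direct image of $g^*\V_\C$ from $S\sm D$ to $S$.

\smallskip
\noindent\textit{Step 1.} We lift $\sigma$ on each component.
\smallskip

Put $\Sigma:=C\cap(D-C)$. Let $\mathcal H\subset\cV_S|_C$ be the kernel of the residue $N$ along $C$. With the induced connection and filtration, $\mathcal H$ is the canonical extension of $\mathcal L|_{C\sm\Sigma}$. The latter underlies a smooth mixed Hodge module, and hence an admissible variation of mixed Hodge structures \cite[Theorem 3.27]{Saito90}.

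At each point of $C$, the residue is, up to a constant, a morphism of type $(-1,-1)$ of limit mixed Hodge structures. It is therefore strict for $F$. Its rank is constant on $C$, so by semicontinuity its rank on each $\cE^p|_C$ is constant too. Consequently,
$$
\mathcal H/F^{p+1}\mathcal H=\ker\left(N:\cQ_{p,S}|_C\to\cQ_{p-1,S}|_C\right)\quad\text{for all }p.
$$
Let $A^\bullet:=[\mathcal H\to\mathcal H\otimes\Omega^1_C(\log\Sigma)]$, with its usual Hodge filtration. Then \eqref{eqn:horizontal} says that
$$
\sigma|_C\in\HH^0(C,A^\bullet/F^{m+1}A^\bullet).
$$
By Steenbrink--Zucker \cite[Section 4]{SZ85}, the filtered complex $(A^\bullet,F)$ underlies a cohomological mixed Hodge complex, so its Hodge spectral sequence degenerates at $E_1$. Hence $\sigma|_C$ lifts to an element
$$
v_C\in\HH^0(C,A^\bullet)=H^0(C,\mathcal L|_C)=:H_C.
$$

\smallskip
\noindent\textit{Step 2.} We glue the lifts.
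\smallskip

The curve $E$ has simple normal crossings, so there is an exact sequence
$$
0\to H^0(E,\mathcal L|_E)\to\bigoplus_CH_C\xrightarrow{\ \delta\ }\bigoplus_{x\in\mathrm{Sing}(E)}V_{x,\C}.
$$
Here $\delta$ takes the difference of the values on the two branches, and it is a morphism of mixed Hodge structures. For $x\in C\cap C'$, both $v_C(x)$ and $v_{C'}(x)$ map to $\sigma(x)$. Thus $\delta((v_C)_C)$ lies in $F^{m+1}$. By strictness, we may subtract elements of $F^{m+1}H_C$ from the $v_C$ so that $\delta((v_C)_C)=0$. This does not change their images in $\cQ_{m,S}|_C$. We obtain $v\in H^0(E,\mathcal L|_E)$ lifting $\sigma|_E$.

Since $\sigma$ is $G$-invariant, we may average $v$ over $G$. By proper base change,
$$
H^0(E,\mathcal L|_E)^G=(g_*\mathcal L)^G_b=V_{b,\C},
$$
and the average is the required class.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:purity}]
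One implication is Lemma \ref{lem:frame}. For the other, we may assume that $b\in\Delta$ and $\dim B\ge2$. Lemma \ref{lem:slice} reduces us to the setting of the previous section, where Propositions \ref{prop:descent} and \ref{prop:lifting} apply.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:insignificant}]
The first assertion is Proposition \ref{prop:sufficiency}. For the second, combine Lemma \ref{lem:regularity} with Theorem \ref{thm:purity} for $m=\lfloor\frac{w-1}{2}\rfloor$.
\end{proof}

The next proof uses the fact that the weight filtration is constant along a fiber of the extended period map. This is part of the analysis of such fibers by Green, Griffiths, and Robles \cite{GGR21}, and we include the argument in the form we need.

\begin{proof}[Proof of Theorem \ref{thm:unipotent}]
By Proposition \ref{prop:sufficiency}, it remains to show that $\Gamma_b$ is unipotent when $\overline\Phi$ is regular at $b$. This is clear if $b\in U$ or $\dim B=1$. Otherwise, all $\lambda_p$ are trivial over $b$ by Lemma \ref{lem:regularity}. Applying Lemma \ref{lem:slice} with $Z=\mathrm{Sing}(\Delta)$, we may assume that $B$ is a surface and $E=g^{-1}(b)_{\rm red}$ is a union of components of $D$. The monodromy around each branch of $\Delta$ at $b$ remains unipotent.

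Let $C$ be a component of $E$, and let $N$ be the logarithm of the monodromy around it. The weight filtration $W(N)$ is a flat filtration of $g^*\V_\Q$ on the complement of $D$ in a neighborhood of $C$. By Lemma \ref{lem:negativity}(2), the graded variations on $C$ have flat Hodge filtrations. Their monodromy is therefore unitary, and their unipotent local monodromies are trivial.

Suppose that another component $C'$ of $D$ meets $C$, with monodromy logarithm $N'$. We have just shown that $N'$ acts by zero on $\gr^{W(N)}$. By \cite[Theorem 3.3]{CK82}, the filtration $W(N+N')$ is the weight filtration of $N'$ relative to $W(N)$. Hence $W(N+N')=W(N)$. If $C'\subset E$, then $W(N)=W(N')$ by symmetry.

These filtrations therefore glue in a neighborhood of $E$. The result is $G$-invariant, so it descends to a filtration $W$ of $\V_\Q$ preserved by $\Gamma_b$.

Let $T$ be the monodromy around a branch of $\Delta$ at $b$. This branch is the image of a branch of some $C'$ as above. Thus a power of $T$ is conjugate in $\Gamma_b$ to $\exp N'$, and acts trivially on $\gr^W$. As $T$ is unipotent, it acts trivially on $\gr^W$ itself. Since a ball is simply connected, $\Gamma_b$ is generated by the conjugates of these elements $T$. Hence $\Gamma_b$ acts trivially on $\gr^W$, and is unipotent.
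\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:families}]
Since $\X$ is smooth, the morphism of mixed Hodge structures $H^w(\X_b,\Q)\to V_b$ is surjective by the local invariant cycle theorem \cite[Corollaire 6.2.9]{BBD82}. Choose $\Delta$ not to contain the image of $T$. After compactifying $T$ and passing to a ramified cover, we may regard it as a model. The specialization map is then the composite of this surjection with \eqref{eqn:evaluation}. Thus the stated condition says that $b$ is insignificant.

By Theorem \ref{thm:insignificant}, it suffices to check the condition for the fibers in (1) and (2). We may discard the points over which $f$ is not flat, as they have codimension at least two. For a nodal fiber, the cokernel of the specialization map embeds in the sum of the groups $H^w$ of the Milnor fibers. These are zero or of type $(\lceil\frac w2\rceil,\lceil\frac w2\rceil)$, so the condition holds. For a Du Bois fiber, the specialization map is an isomorphism on $\gr_F^0$ by \cite{Steenbrink81}, which is enough when $w\le2$.
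\end{proof}

\section{Hypersurfaces in a projective manifold}

Let $Y$ and $L$ be as in Theorem \ref{thm:linear systems}. Put $B:=|L|$, let $\X\subset Y\times B$ be the universal member, and let $f:\X\to B$ be the projection. The variety $\X$ is a projective bundle over $Y$, so it is smooth. Outside a closed subset of codimension at least two, every member is smooth or has a single node \cite{Katz73}. Fix $b=[X]\in B$.

\begin{lem}\label{lem:stalk}
The map $H^{n-1}(X,\Q)\to V_b$ is an isomorphism of mixed Hodge structures.
\end{lem}

\begin{proof}
Let $K:=Rf_*\Q[\dim\X]$. The complement of $\X$ in $Y\times B$ is affine over $B$. By Artin vanishing, ${}^p\mathcal H^i(K)$ is a shifted constant sheaf for $i<0$. By the relative hard Lefschetz theorem, the same holds for $i>0$. These summands in the decomposition theorem \cite{BBD82} contribute only to $H^{n-1+i}(X)$.

A simple summand of ${}^p\mathcal H^0(K)$ supported in codimension $c\ge1$ contributes only in degrees at least $n-1+c$. What remains is the intersection complex of $\V$, whose lowest stalk is $V_b$.
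\end{proof}

To relate the Hodge numbers of $X$ to its singularities, set
$$
\cT_p:=\omega_Y\otimes(P_p/F_p).
$$
By Theorem \ref{thm:Hodge ideals}(1), this is the restriction of $\omega_Y\otimes L^{p+1}$ to a closed subscheme supported on $\{x\mid\wt\alpha_x(X)<p+1\}$. The first step in the next proof is the base change argument of Du Bois and Jarraud, as extended in \cite{FL24}.

\begin{prop}\label{prop:defect}
Let $0\le p\le\lfloor\frac n2\rfloor-1$, and suppose that $\wt\alpha(X)\ge p$. Then
\begin{equation}\label{eqn:equal dimensions}
\dim H^{n-1}(X,\C)/F^{p+1}=\dim H^{n-1}(X_t,\C)/F^{p+1}
\end{equation}
if and only if $H^0(Y,\cT_p)=0$.
\end{prop}

\begin{proof}
Write $P^\bullet:=P_p^\bullet(X)$ and $F^\bullet:=F_p^\bullet(X)$. Since $\wt\alpha(X)\ge p$, we have $P^\bullet/F^\bullet=\cT_p[-n]$. By Theorem \ref{thm:Hodge ideals}(2), all maps $\HH^i(F^\bullet)\to\HH^i(P^\bullet)$ are injective. They are therefore isomorphisms for $i<n$, and we have an exact sequence
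\begin{equation}\label{eqn:defect sequence}
0\to\HH^n(F^\bullet)\to\HH^n(P^\bullet)\to H^0(Y,\cT_p)\to0.
\end{equation}
Since $H^{n+1}_X(Y)\simeq H^{n-1}(X)^*(-n)$, the dimension of $\HH^n(F^\bullet)$ is the left side of \eqref{eqn:equal dimensions}. Denote the right side by $r$.

The natural map
\begin{equation}\label{eqn:to local cohomology}
\HH^i(P^\bullet)\to H_X^{i+1}(Y,\C)
\end{equation}
is injective for $i<n$, by what was just said. It is also injective for $i>n$. Indeed, $P^\bullet$ is the quotient by $\Omega_Y^{\ge n-p}$ of a complex with terms $\Omega^k_Y\otimes L^{a}$, $a\ge1$. That complex has no cohomology in degrees greater than $n$, by Akizuki--Nakano vanishing. Hence $\HH^i(P^\bullet)$ injects into $\HH^{i+1}(\Omega_Y^{\ge n-p})\subset H^{i+1}(Y,\C)$, and this injection factors through \eqref{eqn:to local cohomology}.

\smallskip
\noindent\textit{Step 1.} Base change.
\smallskip

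Replacing $X\subset Y$ by $\X\subset Y\times B$ and using relative differentials, we obtain a complex $\mathcal P^\bullet$ with $B$-flat terms and $\O_B$-linear differentials. Let $\pi:Y\times B\to B$ be the projection. Then $R\pi_*\mathcal P^\bullet$ is perfect and commutes with base change. Over the analytic local ring $R$ of $B$ at $b$, represent it by a minimal complex of finite free modules
$$
\dots\to C^{i-1}\xrightarrow{d^{i-1}}C^i\to\cdots,\qquad C^i\otimes_R\C=\HH^i(P^\bullet).
$$

Let $O$ be the complement of a closed regular neighborhood of $X$ in $Y$, so that $H^\bullet(Y,O)=H^\bullet_X(Y)$. The members close to $X$ are disjoint from $O$. Restricting forms to $O$ and applying the relative Poincar\'e lemma gives a morphism
$$
C^\bullet\to\bigoplus_iH_X^{i+1}(Y,\C)\otimes R[-i]
$$
in the derived category. It is represented by maps $\rho^i:C^i\to H^{i+1}_X(Y,\C)\otimes R$ with $\rho^id^{i-1}=0$, whose reductions at $b$ are the maps \eqref{eqn:to local cohomology}. If \eqref{eqn:to local cohomology} is injective, then so is $\rho^i$, and thus $d^{i-1}=0$. In particular, all differentials other than $d^{n-1}$ vanish.

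If $H^0(Y,\cT_p)=0$, then \eqref{eqn:defect sequence} shows that $d^{n-1}=0$ as well. In this case, $R^n\pi_*\mathcal P^\bullet$ is free at $b$ of rank $\dim\HH^n(F^\bullet)$. This applies to smooth members, so the generic rank is $r$, and \eqref{eqn:equal dimensions} follows. It also applies to nodal members, as $\frac n2\ge p+1$. Hence $R^n\pi_*\mathcal P^\bullet$ is locally free in codimension one on $B$.

\smallskip
\noindent\textit{Step 2.} The module $M:=(R^n\pi_*\mathcal P^\bullet)_b=\operatorname{coker}d^{n-1}$ is torsion-free.
\smallskip

By the Lefschetz hyperplane theorem, the rank of $\ker d^{n-1}$ is the dimension of
$$
F^{n-p}H^n_{X_t}(Y,\C)\simeq F^{n-p-1}H^{n-2}(Y,\C)=:K.
$$
Let $h$ be a local equation of $\X$. Multiplication by the relative form $dh/h$ is independent of $h$ modulo regular forms. It defines a morphism $\Omega_{Y\times B/B}^{\ge n-p-1}[-1]\to\mathcal P^\bullet$, and hence a map
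$$
K\otimes R\to\ker d^{n-1}\subset C^{n-1}.
$$
Reduce this map at $b$ and compose it with $\HH^{n-1}(P^\bullet)\to H^n(Y,\C)$. Up to a nonzero constant, the result is the cup product with $c_1(L)$, which is injective by the hard Lefschetz theorem.

Therefore $K\otimes R$ is a direct summand of $C^{n-1}$. Comparing ranks, we see that it equals $\ker d^{n-1}$. So the image of $d^{n-1}$ is free, and $M$ has projective dimension at most one. By the Auslander--Buchsbaum formula, its associated primes have height at most one. As $M$ is locally free in codimension one, it is torsion-free.

\smallskip
\noindent\textit{Step 3.} The equality \eqref{eqn:equal dimensions} implies $H^0(Y,\cT_p)=0$.
\smallskip

The map $\rho^n$ factors through $M$. Its reduction at $b$ is injective on the subspace $\HH^n(F^\bullet)$, which now has dimension $r$. Composing $\rho^n$ with a suitable linear projection, we obtain a surjection $M\to R^{\oplus r}$ by Nakayama's lemma. Since $M$ is torsion-free of rank $r$, this is an isomorphism. Hence
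$$
\dim\HH^n(P^\bullet)=\dim M\otimes_R\C=r,
$$
and \eqref{eqn:defect sequence} gives $H^0(Y,\cT_p)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear systems}]
Put $m:=\lfloor\frac n2\rfloor-1=\lfloor\frac{w-1}{2}\rfloor$, where $w=n-1$. If $\wt\alpha(X)\ge m+1$, then $\cT_m=0$, and $[X]$ is insignificant by Lemma \ref{lem:stalk} and Proposition \ref{prop:defect}. In particular, nodal members are insignificant. Part (1) now follows from Theorem \ref{thm:insignificant} and Lemma \ref{lem:stalk}. We also obtain the sufficiency in (2).

Conversely, suppose that $p:=\lfloor\wt\alpha(X)\rfloor\le m$. Then $\cT_p$ is a nonzero quotient of $\omega_Y\otimes L^{p+1}$. Under the assumptions of (2), it is globally generated or has finite support. In either case, $H^0(Y,\cT_p)\ne0$. By Proposition \ref{prop:defect} and part (1), the map $\overline\Phi$ is not regular at $[X]$.
\end{proof}

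\begin{proof}[Proof of Corollary \ref{cor:CY}]
Nodal members are $0$-insignificant. By Lemma \ref{lem:regularity} and Theorem \ref{thm:purity}, the moduli map is therefore regular at $[X]$ if and only if $[X]$ is $0$-insignificant. By Lemma \ref{lem:stalk} and Proposition \ref{prop:defect}, this means that $H^0(Y,\cT_0)=0$. The sheaf $\cT_0$ is a quotient of $\omega_Y\otimes L\simeq\O_Y$, so the condition is that $\cT_0=0$. This is equivalent to $\wt\alpha(X)\ge1$, that is, to $X$ being semi-log canonical.
\end{proof}

\begin{thebibliography}{BFMT25}

\bibitem[ADL23]{ADL23} K. Ascher, K. DeVleming, and Y. Liu, \emph{K-stability and birational models of moduli of quartic K3 surfaces}, Invent. Math. \textbf{232} (2023).

\bibitem[BBT23]{BBT23} B. Bakker, Y. Brunebarbe, and J. Tsimerman, \emph{o-minimal GAGA and a conjecture of Griffiths}, Invent. Math. \textbf{232} (2023).

\bibitem[BFMT25]{BFMT25} B. Bakker, S. Filipazzi, M. Mauri, and J. Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture of Prokhorov and Shokurov}, preprint, 2025.

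\bibitem[BBD82]{BBD82} A. Beilinson, J. Bernstein, and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[Bor72]{Borel72} A. Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. \textbf{6} (1972).

\bibitem[Bru18]{Brunebarbe18} Y. Brunebarbe, \emph{Symmetric differentials and variations of Hodge structures}, J. Reine Angew. Math. \textbf{743} (2018).

\bibitem[CK82]{CK82} E. Cattani and A. Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}, Invent. Math. \textbf{67} (1982).

\bibitem[Dol81]{Dolgachev81} I. Dolgachev, \emph{Cohomologically insignificant degenerations of algebraic varieties}, Compositio Math. \textbf{42} (1981).

\bibitem[FL24]{FL24} R. Friedman and R. Laza, \emph{Higher Du Bois and higher rational singularities}, with an appendix by M. Saito, Duke Math. J. \textbf{173} (2024).

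\bibitem[GGR21]{GGR21} M. Green, P. Griffiths, and C. Robles, \emph{Natural line bundles on completions of period mappings}, preprint, 2021.

\bibitem[Gri70]{Griffiths70} P. Griffiths, \emph{Periods of integrals on algebraic manifolds, III}, Publ. Math. IH\'ES \textbf{38} (1970).

\bibitem[HL73]{HL73} H. Hamm and L\^e D.~T., \emph{Un th\'eor\`eme de Zariski du type de Lefschetz}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{6} (1973).

\bibitem[Kat73]{Katz73} N. Katz, \emph{Pinceaux de Lefschetz: th\'eor\`eme d'existence}, SGA 7 II, Expos\'e XVII, Lecture Notes in Math. \textbf{340}, Springer, 1973.

\bibitem[Kol13]{Kollar13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. \textbf{200}, Cambridge Univ. Press, 2013.

\bibitem[LO18]{LOG18} R. Laza and K. O'Grady, \emph{GIT versus Baily--Borel compactification for quartic K3 surfaces}, in Geometry of moduli, Abel Symp. \textbf{14}, Springer, 2018.

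\bibitem[MP20]{MP20} M. Musta\c t\u a and M. Popa, \emph{Hodge ideals for $\Q$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma \textbf{8} (2020).

\bibitem[Par26]{Park26} S. G. Park, \emph{Indeterminacy of period map and Griffiths heights for hypersurfaces}, arXiv:2610.34429.

\bibitem[Sai90]{Saito90} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990).

\bibitem[Sai16]{Saito16} M. Saito, \emph{Hodge ideals and microlocal $V$-filtration}, arXiv:1612.08667.

\bibitem[Sch73]{Schmid73} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973).

\bibitem[Sim90]{Simpson90} C. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[Ste81]{Steenbrink81} J. Steenbrink, \emph{Cohomologically insignificant degenerations}, Compositio Math. \textbf{42} (1981).

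\bibitem[SZ85]{SZ85} J. Steenbrink and S. Zucker, \emph{Variation of mixed Hodge structure. I}, Invent. Math. \textbf{80} (1985).

\bibitem[Zuo00]{Zuo00} K. Zuo, \emph{On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications}, Asian J. Math. \textbf{4} (2000).

\end{thebibliography}

\end{document}
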